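\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\KV}{\mathit{KV}}
\newcommand{\NK}{\mathit{NK}}
\newcommand{\HC}{\mathit{HC}}
\newcommand{\KGL}{\mathit{KGL}}
\newcommand{\BGL}{\mathit{BGL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cdh}{\mathrm{cdh}}
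\newcommand{\rel}{\mathrm{rel}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cofib}{cofib}

\title[Unstable representability]{Unstable representability\\ of homotopy invariant $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a singular base, homotopy invariant $K$-theory is already represented by $\ZZ\times\BGL_\infty$ in the unstable homotopy category of schemes, in a range of degrees which depends only on the dimension of the characteristic zero fibre of the base. We show that this range is optimal. It follows that descent by blow-ups holds before stabilization in this range. The proof also gives $\KV_n(R)\simeq\KH_n(R)$ for all $n\geq3$ and every ring $R$ of positive characteristic.
\end{abstract}

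\maketitle

\section*{Introduction}

D.-C.~Cisinski proved that the spectrum $\KGL$ represents Weibel's homotopy invariant $K$-theory $\KH$ in the \emph{stable} homotopy category of any finite dimensional noetherian scheme, and deduced that $\KH$ satisfies descent by blow-ups \cite[Th\'eor\`emes 2.20 and 3.9]{Cis}. Both theorems have since been extended to non-noetherian schemes and to large classes of stacks \cite{Hoy,KR}, and the second one has been refined to pro-descent for $K$-theory itself \cite{KST}. The spectrum $\KGL$ is obtained from $\ZZ\times\BGL_\infty$ through an infinite telescope of Bott maps. Over a regular base this telescope is constant, by a theorem of F.~Morel and V.~Voevodsky \cite[\S4, Theorem 3.13]{MV}. The algebraic counterpart is Weibel's theorem that the Karoubi--Villamayor groups $\KV_n$ agree with $\KH_n$ for $K_0$-regular rings \cite{W89}. What happens unstably over a singular base is left open in \cite[Remarque 2.22]{Cis}.

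We show here that the telescope becomes constant after an explicit number of steps, whatever the singularities. Let $S$ be a scheme such that $S_\QQ=S\times\Spec\QQ$ is noetherian of dimension $\leq d$ (possibly empty), and let $X$ be a smooth $S$-scheme. Theorem \ref{main} states that the comparison map
\[
c_{i,j}:\ [S^i\wedge\Gm^{\wedge j}\wedge X_+\,,\ \ZZ\times\BGL_\infty]_{\cH_\bullet(S)}\To\KH_{i-j}(X)
\]
is bijective whenever
\[
i\geq2\qquad\text{and}\qquad i+j\geq d-1\,,
\]
and that the first condition may be dropped if $S$ is a $\QQ$-scheme. Thus every $\KH$-group, in positive or negative degree, is an unstable homotopy group of $\BGL_\infty$. In positive characteristic, two Bott maps suffice in every dimension. One might hope that $c_{i,j}$ is always bijective. This is false, and the range above is exact: for every pair $(i,j)$ outside it, we construct a scheme for which $c_{i,j}$ is not surjective (Theorem \ref{sharp}).

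The main step is a statement about an arbitrary associative ring $R$. The homotopy groups $\pi_sK_n(R[\Delta^\bullet])$ have no torsion for $s\geq3$, and rationally they are subquotients of $\NK_{n-s+1}(R\otimes\QQ)$ (Theorem \ref{structure}). We start from F.~Quinn's proof of the Farrell--Jones conjecture for $\ZZ^m$ \cite{Qui}, in the form worked out by J.~Davis \cite{Dav}. From it we deduce the formula for the iterated Nil groups conjectured in \cite[Conjecture 4]{Dav}; for commutative $\QQ$-algebras these groups were computed in \cite{CHWW}. The homotopy groups in question then become Tor groups over a ring of Verschiebung operators, which we can control. To pass from rings to $\cH_\bullet(S)$ we follow the method of affine excision of Morel, Schlichting and Asok--Hoyois--Wendt \cite{AHW}, with an argument of W.~van der Kallen \cite{vdK} in place of their homotopy invariance hypothesis. The last section draws the consequences for descent.

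Throughout, schemes are quasi-compact and quasi-separated, and smooth morphisms are of finite presentation. Rings are unital unless we say otherwise.

\section{Polynomial homotopies in Bass $K$-theory}

\begin{paragr}\label{notation}
In this section $R$ is an associative ring. We write $K^B(R)$ for its non-connective $K$-theory spectrum, $K_n(R)$ for the homotopy groups, and $K_{\geq a}(R)$, $K_{<a}(R)$ for the Postnikov truncations. If $F$ is a functor from rings to spectra or to abelian groups, $|F|(R)$ denotes the realization of $F(R[\Delta^\bullet])$. This only involves the functor $P\mapsto F(R\otimes P)$ on polynomial rings $P$. We have $\KH=|K^B|$, and $\KV_n=\pi_n|K_{\geq1}|$ for $n\geq1$; see \cite[IV.11 and IV.12]{Kbook}. The spectrum $|K_{\geq0}|$ is the naive homotopy invariant $K$-theory of \cite[2.1]{Cis}. For each integer $a$ there is a fibre sequence
\begin{equation}\label{fibseq}
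|K_{\geq a}|\To\KH\To|K_{<a}|\,.
\end{equation}
Put $E_{s,n}(R)=\pi_sK_n(R[\Delta^\bullet])$. The skeletal filtration gives a strongly convergent spectral sequence
\begin{equation}\label{ss}
E^2_{s,n}=E_{s,n}(R)\quad(s\geq0,\ n<a)\quad\Longrightarrow\quad\pi_{s+n}|K_{<a}|(R)\,.
\end{equation}

If $F$ takes values in abelian groups, $NF(R)$ is the kernel of the map $F(R[t])\to F(R)$ given by $t=0$. Thus $N^mF(R)$ consists of the elements of $F(R[t_1,\dots,t_m])$ which vanish on each hyperplane $t_k=0$. Let $p_k:N^mF\to N^{m-1}F$ be evaluation at $t_k=1$. We denote by $C(F)$ the complex with terms $N^mF$, $m\geq0$, and differential $\sum_k(-1)^{k-1}p_k$. The next lemma is the usual comparison of simplices and cubes.
\end{paragr}

\begin{lemma}\label{cubes}
We have $|NF|\simeq0$ and $\pi_s|F|\simeq H_sC(F)$.
\end{lemma}

\begin{proof}
The first assertion expresses the homotopy invariance of $|F|$. The complex $C(NF)$ is acyclic as well. Indeed, for any $G$, evaluation at $1$ defines a map $C(NG)\to C(G)$, for which the identifications $N^m(NG)=N^{m+1}G$ form a null-homotopy. The identity of $NF$ factors through this map for $G=NF$, by means of $x(t)\mapsto x(ut)$.

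Hence the homology functors of $F(-[\Delta^\bullet])$ and of $C(F)$ are killed by $N$. For a functor killed by $N$, both complexes reduce to that functor placed in degree $0$. It follows that both edge inclusions into the double complex $C(F)(R[\Delta^\bullet])$ are quasi-isomorphisms.
\end{proof}

\begin{paragr}\label{operators}
Write $\{u\}$ for the class in $K_1$ of a unit $u$. The fundamental theorem \cite[V.8]{Kbook} gives a natural decomposition
\[
K_n(R[t^{\pm1}])=K_n(R)\oplus\{t\}K_{n-1}(R)\oplus N^+\oplus N^-\,,
\]
where $N^+$ and $N^-$ are the copies of $\NK_n(R)$ coming from $R[t]$ and $R[t^{-1}]$.

For $e\geq1$, the substitution $t\mapsto t^e$ induces an endomorphism $V_e$ of $\NK_*(R)$, and its transfer induces an endomorphism $F_e$. We shall use the following classical facts \cite{Far,Sti,W81}.
\begin{itemize}
\item[(a)] The operators $V_e$ and $F_e$ are $K_*(\ZZ)$-linear and multiplicative in $e$. We have $F_eV_e=e$, and $F_eV_{e'}=V_{e'}F_e$ if $e$ and $e'$ are coprime.
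\item[(b)] Each element is killed by $F_e$ for all large $e$. (On nilpotent endomorphisms, $F_e$ is given by $\nu\mapsto\nu^e$.)
\item[(c)] We have $\NK_*(R)\otimes\QQ\simeq\NK_*(R\otimes\QQ)$.
\end{itemize}
As always, negative degrees reduce to positive ones by replacing $R$ with an iterated suspension ring.
\end{paragr}

\begin{lemma}\label{tau}
The graded subgroups $N^+$ and $N^-$ of $K_*(R[t^{\pm1}])$ are stable under multiplication by $\{t\}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $N^+$. Let $x\in\NK_n(R)$. In the localization sequence of $R[t]\to R[t^{\pm1}]$, the boundary of $\{t\}x$ is, up to sign, the product of $x$ with the class of $\ZZ[t]/(t)$. This product factors through restriction to $t=0$, so it vanishes. Hence $\{t\}x$ lies in $K_{n+1}(R[t])$. Let $\gamma(x)\in K_{n+1}(R)$ be its value at $t=0$. This is natural in $R$, and we must show that it is zero.

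Put $y=x(\lambda t)\in\NK_n(R[\lambda])$. Over $R[\lambda^{\pm1}]$, the automorphism $t\mapsto\lambda t$ takes $\{t\}x$ to $\{\lambda\}y+\{t\}y$. Setting $t=0$ gives $\gamma(x)=\gamma(y)$ in $K_{n+1}(R[\lambda^{\pm1}])$, hence in its subgroup $K_{n+1}(R[\lambda])$. Setting $\lambda=0$ now gives $\gamma(x)=0$.
\end{proof}

\begin{paragr}\label{quinn}
Let $\Lambda=\ZZ[\eta]/(2\eta)$, with $\eta$ of degree $1$. Let $\Lambda_m$ be the graded $\Lambda$-algebra generated by symbols $\tau_w$ of degree $1$, additive in $w\in\ZZ^m$, subject to $\tau_w^2=\eta\tau_w$. The symbols anticommute, and the square-free monomials in any basis of $\ZZ^m$ form a $\Lambda$-basis of $\Lambda_m$. Since $\{u\}\{u\}=\{-1\}\{u\}$, the algebra $\Lambda_m$ acts on the $K$-groups of $R[\ZZ^m]=R[t_1^{\pm1},\dots,t_m^{\pm1}]$ by $\eta\mapsto\{-1\}$ and $\tau_w\mapsto\{t^w\}$. Here $\eta^4$ acts as zero, because $\{-1\}$ is the image of the Hopf map.

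Write $\tau=\tau_1\in\Lambda_1$. By Lemma \ref{tau}, the graded group $M=\NK_*(R)$ is a $\Lambda_1$-module. A vector $v\in\ZZ^m$ defines a map $\Lambda_1\to\Lambda_m$, $\tau\mapsto\tau_v$, and a map $v_*:M\to K_*(R[\ZZ^m])$ induced by $t\mapsto t^v$. We obtain
\[
M_v=\Lambda_m\otimes_{\Lambda_1,v}M\To K_*(R[\ZZ^m])\,,\qquad a\otimes x\longmapsto a\cdot v_*x\,.
\]
Quinn's theorem \cite{Qui} says that, for every ring $R$, these maps induce an isomorphism
\begin{equation}\label{FJ}
\big(\Lambda_m\otimes_\Lambda K_*(R)\big)\ \oplus\bigoplus_{v\ \mathrm{primitive}}M_v\ \simeq\ K_*(R[\ZZ^m])\,.
\end{equation}
This form of it is \cite[Theorem 1, Corollary 2 and Remark 8]{Dav}. To match the notation, complete $v$ to a basis $v,w_2,\dots,w_m$. Then $M_v$ is a sum of $2^{m-1}$ shifted copies of $M$, indexed by the square-free monomials in the $\tau_{w_k}$. The map used in \emph{loc.~cit.} is the assembly map for the ring $R[t^{\pm v}]$ and the group spanned by the $w_k$, which is multiplication by these monomials. The vectors $v$ and $-v$ account for the two Nil summands attached to a maximal cyclic subgroup.
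\end{paragr}

\begin{prop}\label{davis}
The subgroup $N^mK_*(R)$ of $K_*(R[\ZZ^m])$ is the direct sum of the $M_v$, where $v$ runs over the primitive vectors of $\ZZ_{>0}^m$.
\end{prop}

\begin{proof}
The fundamental theorem for the variable $t_k$ gives
\[
K_*(R[\ZZ^m])=L_k\oplus N_k^+\oplus N_k^-\,,
\]
where $L_k$ is the sum of the first two terms in \ref{operators}. By Lemma \ref{tau}, all three summands are $\Lambda_m$-submodules. The group $K_*(R)$ lies in $L_k$, and $v_*M$ lies in $L_k$, $N_k^+$ or $N_k^-$ according as $v_k$ is zero, positive or negative. Comparing with \eqref{FJ}, we find $N_k^+=\bigoplus_{v_k>0}M_v$. Finally $N^mK_*(R)=\bigcap_kN_k^+$, as one sees by applying in turn the projections onto the $N^+_k$, which are natural in the coefficient ring.
\end{proof}

\begin{paragr}
Let $\cA=\bigoplus_{e\geq1}\Lambda_1V_e$ be the graded $\Lambda$-algebra in which the $V_e$ have degree $0$ and
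\[
V_eV_{e'}=V_{ee'}\,,\qquad V_e\tau=e\tau V_e\,.
\]
Since $\{t^e\}=e\{t\}$, the group $\NK_*(R)$ is a left $\cA$-module. We make $\Lambda$ a right $\cA$-module by letting $\tau$ act as $0$ and each $V_e$ as $1$. For a graded left $\cA$-module $M$, we write $\Tor_q(M)$ for the graded group $\Tor_q^\cA(\Lambda,M)$.
\end{paragr}

\begin{prop}\label{tor}
For $s\geq2$, the group $E_{s,n}(R)$ is the degree $n$ part of $\Tor_{s-1}(\NK_*(R))$. For $s=1$, it is a subgroup of it.
\end{prop}

\begin{proof}
Let $B_m=\bigoplus_v\Lambda_m[v]$, the sum being over all $v\in\ZZ^m_{>0}$. For $m\geq1$ this is a right $\cA$-module, with $[v]\tau=\tau_v[v]$ and $[v]V_e=[ev]$. It is free: it is the sum over primitive $v$ of the modules $\Lambda_m\otimes_{\Lambda_1,v}\cA$, and $\Lambda_m$ is free over $\Lambda_1$ for such $v$. Put $B_0=\Lambda$.

Omitting the $k$-th coordinate defines $\cA$-linear maps $p_k:B_m\to B_{m-1}$, and $\sum_k(-1)^{k-1}p_k$ makes $B_\bullet$ a complex. Embed $\ZZ^m$ in $\ZZ^{m+1}$ by the last coordinates and set $\sigma(a[v])=a[(1,v)]$. Then $p_1\sigma=1$ and $p_{k+1}\sigma=\sigma p_k$, so $\sigma$ is a $\Lambda$-linear contraction. Hence $B_{\bullet+1}$ is a free resolution of $\Lambda$.

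By Proposition \ref{davis}, the formula $a[v]\otimes x\mapsto a\cdot v_*x$ gives isomorphisms
\[
B_m\otimes_\cA\NK_*(R)\simeq N^mK_*(R)\qquad(m\geq1)\,.
\]
They commute with the $p_k$. We conclude by Lemma \ref{cubes}.
\end{proof}

\begin{lemma}\label{koszul}
Let $M$ be a graded $\cA$-module with $\eta^4M=0$. Assume given, for each prime $\ell$, a locally nilpotent $\Lambda$-linear operator $F_\ell$ on $M$ which satisfies $F_\ell V_\ell=\ell$ and commutes with $V_{\ell'}$ for all primes $\ell'\neq\ell$.
\begin{itemize}
\item[(i)] If $M$ is killed by a prime $p$, then $\Tor_q(M)=0$ for $q\geq2$.
\item[(ii)] If $M$ is a $\QQ$-vector space, then $\Tor_q(M)_n$ is a subquotient of $M_{n-q}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\eta M=0$. This is automatic in (ii), and in (i) we use the finite filtration by the $\eta^kM$. The resolution $B_{\bullet+1}$ remains exact modulo $\eta$, so $\Tor_q(M)=\Tor_q^{\bar\cA}(\ZZ,M)$ with $\bar\cA=\cA/\eta$.

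We have $\bar\cA=\Gamma\oplus\tau\Gamma$, where $\Gamma\simeq\bar\cA/\tau\bar\cA$ is the polynomial ring on the $V_\ell$, $\ell$ prime. Left multiplication by $\tau$ gives a resolution
\[
\cdots\To\bar\cA\To\bar\cA\To\bar\cA\To\Gamma\To0
\]
by free right $\bar\cA$-modules. It is a complex of $(\Gamma,\bar\cA)$-bimodules if $V_\ell$ acts on the $b$-th copy of $\bar\cA$ by left multiplication by $\ell^bV_\ell$. Tensor it on the left with the Koszul resolution of $\ZZ$ over $\Gamma$, and on the right with $M$. We get a spectral sequence
\[
H_a\big((\ell^bV_\ell-1)_\ell\,;\,M_{n-b}\big)\ \Longrightarrow\ \Tor_{a+b}(M)_n\qquad(a,b\geq0)\,,
\]
whose first term is Koszul homology.

The operators $\ell^bV_\ell-1$, for the primes $\ell$ invertible on $M$, form a regular sequence on $M$. To see this, note that $F_\ell$ and $V_\ell$ act on the quotient of $M$ by finitely many of these operators attached to other primes. If $x=\ell^bV_\ell x$ in that quotient, then $F_\ell x=\ell^{b+1}x$, so $x=0$ by local nilpotence.

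In case (ii) only the terms with $a=0$ remain, which gives the result. In case (i) the terms with $b\geq1$ vanish, because $p^bV_p-1=-1$ on $M$. For $b=0$, the terms with $a\geq2$ vanish, because every prime but one is invertible on $M$.
\end{proof}

\begin{thm}\label{structure}
Let $R$ be an associative ring, $n$ an integer, and $s\geq1$.
\begin{itemize}
\item[(i)] The group $E_{s,n}(R)$ is torsion free if $s\geq3$, or if $R$ is a $\QQ$-algebra.
\item[(ii)] The group $E_{s,n}(R)\otimes\QQ$ is a subquotient of $\NK_{n-s+1}(R\otimes\QQ)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $M=\NK_*(R)$. By \ref{operators}, Lemma \ref{koszul} applies to $M\otimes\QQ$, to $M/p$, and to the kernel $M[p]$ of multiplication by a prime $p$. Together with Proposition \ref{tor}, this gives (ii).

For $q\geq2$, multiplication by $p$ on $\Tor_q(M)$ is the composite
\[
\Tor_q(M)\To\Tor_q(pM)\To\Tor_q(M)\,.
\]
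Both maps are injective, since $\Tor_q(M[p])=0$ and $\Tor_{q+1}(M/p)=0$. If $R$ is a $\QQ$-algebra, all the $\Tor_q(M)$ are $\QQ$-vector spaces. This proves (i).
\end{proof}

\begin{cor}\label{range}
Assume that $\NK_k(R\otimes\QQ)=0$ for all $k\leq-d$. If
\[
n\geq a+2\qquad\text{and}\qquad n\geq d+2a-1\,,
\]
then $|K_{\geq a}|(R)\to\KH(R)$ is bijective on $\pi_n$ and injective on $\pi_{n-1}$. For a $\QQ$-algebra, the first inequality may be replaced by $n\geq a$.
\end{cor}

\begin{proof}
By \eqref{fibseq}, it suffices to show that $\pi_n|K_{<a}|(R)=0$ for all such $n$. Suppose $s+k=n$ with $k<a$. Then $s\geq3$ (respectively $s\geq1$), and $k-s+1\leq2a-1-n\leq-d$. So $E_{s,k}(R)=0$ by the theorem, and we apply \eqref{ss}.
\end{proof}

\begin{cor}\label{KV}
Under the same hypothesis, $\KV_n(R)\simeq\KH_n(R)$ for $n\geq\max(3,d+1)$. In particular, this holds for all $n\geq3$ if $R$ is an associative ring of positive characteristic.
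\end{cor}

\begin{proof}
Take $a=1$.
\end{proof}

\section{Representability in the unstable homotopy category}

\begin{paragr}\label{witt}
In this section and the next, rings are commutative. Let $W(A)$ be the ring of big Witt vectors of $A$, and $W_m(A)$ its quotient of length $m$. The latter is filtered by ideals, with graded pieces $\{V_k[a]\}\simeq A$ for $1\leq k\leq m$. A Witt vector $w$ acts on the $k$-th piece through its ghost component $\mathrm{gh}_k(w)$, so the Teichm\"uller element $[f]$ acts as $f^k$. It follows that $W_m(A_f)=W_m(A)[1/[f]]$, and that the $[g_i]$ generate the unit ideal of $W_m(A)$ if the $g_i$ generate that of $A$.

We recall three properties of $\NK_n$, valid for every integer $n$ \cite{Sti,W81,Vor}.
\begin{itemize}
\item[(a)] The group $\NK_n(A)$ is naturally a $W(A)$-module, with $[f]$ acting by $t\mapsto ft$. Each element is killed by the kernel of $W(A)\to W_m(A)$ for some $m$.
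\item[(b)] For a finite free $A$-algebra $C$, the transfer $\NK_n(C)\to\NK_n(A)$ is $W(A)$-linear and commutes with base change.
\item[(c)] We have $\NK_n(A_f)=\NK_n(A)[1/[f]]$.
\end{itemize}
Property (c) requires no hypothesis on $f$. Indeed, the right hand side is $K_n(A')/K_n(A)$ with $A'=A\oplus tA_f[t]$. The map $A\to A'$ is flat and is an isomorphism modulo $f$, so excision \cite[Theorem 7.1]{TT} applies.

The following lemma is essentially due to van der Kallen \cite{vdK}. We give the argument, since we need it for arbitrary rings.
\end{paragr}

\begin{lemma}\label{etale}
If $A\to B$ is \'etale, then $\NK_n(B)$ is generated as a $W(B)$-module by the image of $\NK_n(A)$.
\end{lemma}

\begin{proof}
By \ref{witt}, the assertion is local on $\Spec B$. We may thus assume that $B$ is standard \'etale, so that $B=C_g$ with $C$ finite free over $A$. It suffices to treat the image $y_B$ of an element $y\in\NK_n(C)$. Put $D=B\otimes_AC$. The multiplication $D\to B$ is the projection onto a direct factor. If $e\in D$ is the corresponding idempotent, then $y_B=\mathrm{tr}_{D/B}([e]\,y_D)$.

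We claim that $W_m(B)\otimes W_m(C)\to W_m(D)$ is surjective. Passing to graded pieces, it is enough to see that $\mathrm{gh}_k(W(B))$ spans $B$ over $A$. This span contains $kB$. If $p^c$ is the exact power of a prime $p$ dividing $k$, it also contains the elements $(k/p^c)b^{p^c}$. These span $B/p$, because the relative Frobenius of an \'etale map is bijective. The claim follows.

Taking $m$ large and writing $[e]=\sum b_ic_i$ in $W_m(D)$, we get
\[
y_B=\sum b_i\cdot\big(\mathrm{tr}_{C/A}(c_iy)\big)_B\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{surj}
Let $A\to B$ be \'etale, and let $f\in A$ be such that $A/f\simeq B/f$. Then $\NK_n(A_f)\oplus\NK_n(B)\to\NK_n(B_f)$ is surjective.
\end{lemma}

\begin{proof}
By Lemma \ref{etale}, the target is generated by elements $[f]^{-c}wx$ with $w\in W(B)$ and $x\in\NK_n(A)$. Since $B=A+f^{ck}B$ for all $k$, we have $W_m(B)=W_m(A)+[f]^cW_m(B)$. Take $m$ large and write $w=w'+[f]^cw''$ accordingly. Then $[f]^{-c}wx=[f]^{-c}w'x+w''x$.
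\end{proof}

\begin{paragr}\label{HS}
Let $S$ be a scheme, and let $\cH_\bullet(S)$ be the homotopy category of pointed $\AA^1$-invariant Nisnevich sheaves of spaces on smooth $S$-schemes. By \cite[\S\S2.3, 3.2 and 3.3]{AHW}, restriction to the smooth $S$-schemes which are affine identifies Nisnevich sheaves with the presheaves satisfying \emph{affine excision}. This means that the value on the empty scheme is contractible, and that the square $(A,A_f,B,B_f)$ of Lemma \ref{surj} is always sent to a homotopy cartesian square.

The presheaves $\ZZ\times\BGL_\infty$ and $\Omega^\infty K^B$ define the same object of $\cH_\bullet(S)$; see \cite[\S4]{MV} and \cite[Remarque 2.17]{Cis}. Over any base, this holds because $\BGL_\infty(R)\to\BGL_\infty(R)^+$ becomes an equivalence after applying $|-|$, while $K_0$ is Zariski locally $\ZZ$. Let $\cK$ be the $\AA^1$-invariant Nisnevich sheaf associated with either presheaf. Since $\Omega^\infty\KH$ is itself such a sheaf, there is a canonical map $\cK\to\Omega^\infty\KH$.
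\end{paragr}

\begin{prop}\label{affine}
If $\Spec R$ is smooth over $S$, then $\cK(\Spec R)\simeq\Omega^\infty|K_{\geq0}|(R)$.
\end{prop}

\begin{proof}
The functor $\Omega^\infty$ commutes with realizations of connective spectra, so $\Omega^\infty|K_{\geq0}|$ is the $\AA^1$-localization of the presheaf $\Omega^\infty K^B$. It remains to check that it satisfies affine excision. Since $K^B$ does \cite{TT}, the cofibre of
\[
K_{\geq0}(A)\To K_{\geq0}(A_f)\times_{K_{\geq0}(B_f)}K_{\geq0}(B)
\]
is $G(A)[-1]$, where $G(A)=\coker\big(K_0(A_f)\oplus K_0(B)\to K_0(B_f)\big)$. Lemma \ref{surj}, applied to polynomial rings over $A$, shows that $G(A[\Delta^\bullet])$ is constant. The corresponding cofibre for $|K_{\geq0}|$ is therefore again concentrated in degree $-1$, and the square becomes cartesian after applying $\Omega^\infty$.
\end{proof}

\begin{lemma}\label{Gm}
For a functor $F$ from rings to spectra, let $F^{\langle j\rangle}(R)$ be the summand of $F(R[z_1^{\pm1},\dots,z_j^{\pm1}])$ which is trivial on each $z_k=1$. Multiplication by $\{z_1\}\cdots\{z_j\}$ induces compatible equivalences
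\[
|K_{\geq a-j}|[j]\simeq|K_{\geq a}|^{\langle j\rangle}\qquad\text{and}\qquad\KH[j]\simeq\KH^{\langle j\rangle}\,.
\]
\end{lemma}

\begin{proof}
By the fundamental theorem, $K^B[j]\to(K^B)^{\langle j\rangle}$ is injective on homotopy groups, and the cokernels are finite sums of functors $N^kK_n$ with $k\geq1$. The same then holds after truncation. These functors are killed by $|-|$, by Lemma \ref{cubes}.
\end{proof}

\begin{paragr}\label{comparison}
The map $\cK\to\Omega^\infty\KH$ and Lemma \ref{Gm} define, for $i,j\geq0$, the maps $c_{i,j}$ of the introduction. By Proposition \ref{affine}, for $X=\Spec R$ the map $c_{i,j}$ is identified with
\[
\pi_{i-j}|K_{\geq-j}|(R)\To\KH_{i-j}(R)\,.
\]
\end{paragr}

\begin{thm}\label{main}
Let $d\geq0$, and let $S$ be a scheme such that $S_\QQ$ is noetherian of dimension $\leq d$. Let $X$ be a smooth $S$-scheme, and let $i,j\geq0$. If $i\geq2$ and $i+j\geq d-1$, then
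\[
c_{i,j}:\ [S^i\wedge\Gm^{\wedge j}\wedge X_+\,,\ \ZZ\times\BGL_\infty]_{\cH_\bullet(S)}\To\KH_{i-j}(X)
\]
is bijective, and $c_{i-1,j}$ is injective. If $S$ is a $\QQ$-scheme, then $c_{i,j}$ is bijective as soon as $i+j\geq d-1$.
\end{thm}

\begin{proof}
Suppose first that $X=\Spec R$. Zariski locally, $R\otimes\QQ$ is \'etale over a polynomial ring $A[x_1,\dots,x_m]$, with $A$ noetherian of dimension $\leq d$. By the theorem of Kerz, Strunk and Tamme \cite[Theorem B]{KST}, the ring $A$ is $K_k$-regular for all $k\leq-d$. Lemma \ref{etale} and \ref{witt} then give $\NK_k(R\otimes\QQ)=0$ for $k\leq-d$. In view of \ref{comparison}, the result is Corollary \ref{range} with $a=-j$ and $n=i-j$.

For the general case, fix $j$ and let $i_0\geq0$ be the least value of $i$ allowed by the statement. Consider the map of infinite loop spaces
\[
(\Omega^j_{\Gm}\cK)(X)\To(\Omega^j_{\Gm}\Omega^\infty\KH)(X)\,.
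\]
For affine $X$, Corollary \ref{range} shows that its homotopy fibres are $(i_0-2)$-truncated. Both sides are Nisnevich sheaves in $X$, so in general this map is a homotopy limit of the maps attached to affine schemes. Truncated maps are stable under homotopy limits, whence the theorem.
\end{proof}

\begin{cor}\label{bott}
Let $T=S^1\wedge\Gm$. If $k\geq2$ and $2k\geq d-1$, then
\[
\mathbf{R}\Omega^k_T(\ZZ\times\BGL_\infty)\simeq\Omega^\infty\KH\qquad\text{in }\cH_\bullet(S)\,.
\]
In particular, $k=2$ works for every scheme of positive characteristic.
\end{cor}

\begin{proof}
Apply the theorem with $j=k$ and all $i\geq k$.
\end{proof}

\begin{rem}
The stable representability theorem \cite[Th\'eor\`eme 2.20]{Cis} amounts to the statement of Corollary \ref{bott} after passing to the colimit over $k$.
\end{rem}

\section{Optimality of the range}

\begin{paragr}
By \eqref{fibseq} and \ref{comparison}, the map $c_{i,j}$ for $X=S=\Spec R$ is surjective if and only if
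\[
o_{i,j}(R):\KH_{i-j}(R)\To\pi_{i-j}|K_{<-j}|(R)
\]
is zero. We first show how to increase $j$, and then give examples with $j=0$. We use excision for $K_n$ with $n\leq0$, and excision and nil-invariance for $\KH$ \cite[III.4 and IV.12]{Kbook}.
\end{paragr}

\begin{lemma}\label{double}
Let $Q\to R$ be a surjection with $Q$ regular noetherian, and put $R'=Q\times_RQ$. If $j\geq0$ and $o_{i,j}(R)\neq0$, then $o_{i,j+1}(R')\neq0$.
\end{lemma}

\begin{proof}
Let $\Pi=K^B(Q)\times_{K^B(R)}K^B(Q)$. There are maps
\[
K^B(R')\To\Pi\longleftarrow K^B(R)[-1]\,,
\]
natural with respect to tensoring with polynomial rings. Both are bijective on $\pi_n$ for $n\leq-2$: the first by excision, the second because regular rings have no negative $K$-groups. Hence $|K_{<-j-1}|(R')\simeq|K_{<-j}|(R)[-1]$. Moreover $\KH(R')\simeq|\Pi|$. Under these identifications, $o_{i,j}(R)$ is the composite of the boundary $\KH_{i-j}(R)\to\KH_{i-j-1}(R')$ with $o_{i,j+1}(R')$.
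\end{proof}

Note that if $R=Q/f$ is a hypersurface, then $R'=Q[y]/(y^2-fy)$ is again a hypersurface, of dimension one more.

\begin{prop}\label{ex0}
Over any field $k$, there is a hypersurface $\Spec R$ in a smooth affine threefold such that $o_{0,0}(R)\neq0$.
\end{prop}

\begin{proof}
Let $Q=k[a,b,(1-a)^{-1}]$, let $C=Q/(b^2-a^3)=k[t^2,t^3,(1-t^2)^{-1}]$, and let $R=Q\times_CQ$. The normalization of $C$ is $\tilde C=k[t,(1-t^2)^{-1}]$, and the conductor square gives $\KH(C)\simeq K^B(\tilde C)$. The unit $1+t$ of $\tilde C$ thus has a boundary $\partial\{1+t\}\in\KH_0(R)$.

Suppose that this class comes from $K_0(R)$. Compare the Mayer--Vietoris sequences of $K$ and $\KH$, which agree on $Q$. We find that $\{1+t\}$ is in the image of $K_1(C)\to K_1(\tilde C)$. Taking determinants gives $1+t\in C$, which is false.
\end{proof}

\begin{prop}\label{exp}
For every prime $p$, there is an $\FF_p$-algebra $R$ of finite type such that $o_{1,0}(R)\neq0$.
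\end{prop}

\begin{proof}
In this proof $P$ runs over the polynomial $\FF_p$-algebras. For a nilpotent algebra $I$, let $U(I)$ be the functor $P\mapsto1+I\otimes P$. It has a finite filtration with graded pieces of the form $V\otimes P$, so $|U(I)|\simeq0$.

Let $I$ and $I'$ be the augmentation ideals of $\FF_p[g]/(g^p-1)$ and $\FF_p[g,h]/(g^p-1,h^p-1)$. Sending $g$ to $g$, $h$ and $gh$ defines three maps $I\to I'$, and hence a homomorphism
\[
U(I)^3\To U(I')\,,\qquad(\alpha,\beta,\gamma)\longmapsto\alpha(g)\beta(h)\gamma(gh)\,.
\]
On its kernel we have $\alpha=\beta=\gamma^{-1}$ and $\gamma(gh)=\gamma(g)\gamma(h)$. As $P$ is a domain, $\gamma$ is then a power of $g$. So the kernel is the constant functor $\ZZ/p$, and the cokernel $G$ satisfies $\pi_2|G|=\ZZ/p$.

Next we realize $G$ as a negative $K$-group. For a non-unital commutative $\FF_p$-algebra $J$ and $n\leq0$, let $\mathbf K_n(J)$ be the functor $P\mapsto K_n(J\otimes P)$. Say that $J$ is $n$-connective if $\mathbf K_k(J)=0$ for $k<n$. Let $SJ$ be the augmentation ideal of the symmetric algebra on the vector space $J$, and let $LJ$ be the kernel of $SJ\to J$. We have $\mathbf K_n(SJ)=0$, so $\mathbf K_{n-1}(LJ)\simeq\mathbf K_n(J)$ for $n\leq0$. If $u:J'\to J$ is a map of $n$-connective algebras, the extension
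\[
0\To LJ\To J'\times_JSJ\To J'\To0
\]
shows that $J'\times_JSJ$ is $(n-1)$-connective, and that its $\mathbf K_{n-1}$ is the cokernel of $\mathbf K_n(u)$. Any other map $u':J'\to J$ yields $Lu':LJ'\to J'\times_JSJ$, which induces on $\mathbf K_{n-1}$ the composite of $\mathbf K_n(u')$ with the projection onto this cokernel.

The algebras $LI$ and $LI'$ are $0$-connective, by nil-invariance. The exact sequence connecting $K_1$ and $K_0$ gives $\mathbf K_0(LI)=U(I)$ and $\mathbf K_0(LI')=U(I')$. Apply the preceding construction three times, starting from the three maps $LI\to LI'$. We obtain an algebra $J$ with $\mathbf K_{-3}(J)=G$, so that $E_{2,-3}(\FF_p\oplus J)\neq0$. By continuity, $E_{2,-3}(R_0)\neq0$ for some finitely generated subalgebra $R_0$. By the fundamental theorem, $E_{2,-1}(R_1)\neq0$ for $R_1=R_0[z_1^{\pm1},z_2^{\pm1}]$.

On $\FF_p$-algebras, Theorem \ref{structure} and \eqref{ss} give $\pi_1|K_{<0}|=E_{2,-1}$, and $\pi_n|K_{<0}|=0$ for $n\geq2$. So on affine schemes $E_{2,-1}$ is the fibre of $\cK\to\Omega^\infty\KH$, and is therefore a Zariski sheaf. Choose $c\in E_{2,-1}(R_1)$ with a non-zero germ at some point. Its boundary in $\pi_0|K_{\geq0}|(R_1)$ dies in $\KH_0$, so it is represented by a class of rank zero in $K_0(R_1)$. This class vanishes on an affine neighbourhood $\Spec R$ of the point. The restriction of $c$ to $R$ is then a non-zero element of the image of $o_{1,0}(R)$.
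\end{proof}

\begin{paragr}\label{hyp}
We turn to characteristic zero. Fix $r\geq1$, and put
\[
d=r+2\,,\qquad N=d(d+1)\,,\qquad f=x_0^N+\dots+x_d^N\,,\qquad h=(x_0\cdots x_d)^d\,.
\]
Let $R$ be the local ring at the origin of the hypersurface $f+x_0h=0$ in $\AA^{d+1}_\QQ$, and let $Y$ be the blow-up of its closed point. The exceptional divisor is the Fermat hypersurface $D=\{f=0\}\subset\PP^d$, of dimension $r+1$. Since $D$ is smooth, $Y$ is regular. The ideal $I$ of $D$ satisfies $I^k/I^{k+1}=\cO_D(k)$.

Differential forms are taken over $\QQ$. Let $\cL^\bullet$ be the kernel of $\Omega^\bullet_Y\to\Omega^\bullet_D$, so that $\cL^0=I$. The superscript $\leq r$ denotes brutal truncation.
\end{paragr}

\begin{lemma}\label{hodge}
The map $H^{r+1}(Y,\cL^{\leq r})\to H^{r+1}(Y,I)$ is not zero.
\end{lemma}

\begin{proof}
Let $\hat Y$ be the completion of $Y$ along $D$. For $q>0$ the modules $H^q(Y,\cL^p)$ have finite length, so they are unchanged by completion. The map from $H^{r+1}(Y,\cL^{\leq r})$ to the same group for $\hat Y$ is therefore surjective, and we may work on $\hat Y$.

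Let $\cD$ be the smooth projective formal family $f+th=0$ over $\QQ[[t]]$. The projection $Y\to\PP^d$ and the function $t=x_0$ define a map $\varphi:\hat Y\to\cD$, which identifies $D$ with the special fibre. Let $H$ be the relative de Rham cohomology of $\cD$ in degree $r+1$, with Hodge filtration $F^\bullet$ and Gauss--Manin operator $\nabla=\nabla_{d/dt}$. By Hodge degeneration, $H^{r+1}(\cD,\Omega_\rel^{\leq p})$ is the free module $H/F^{p+1}$. Let $\cM^\bullet$ be the complex of continuous forms on $\cD$ whose pullback to $D$ is zero. There is an exact sequence
\[
0\To dt\wedge\Omega_\rel^{\leq r-1}[-1]\To\cM^{\leq r}\To t\,\Omega_\rel^{\leq r}\To0\,,
\]
whose connecting map $t(H/F^{r+1})\to H/F^r$ is induced by $\nabla$ \cite{KO}.

For $y\in F^r$, set
\[
\xi=\sum_{k\geq0}(-1)^k\frac{t^{k+1}}{(k+1)!}\nabla^ky\ \in\ tH\,.
\]
Then $\nabla\xi=y\in F^r$, so $\xi$ lifts to $H^{r+1}(\cD,\cM^{\leq r})$. By Griffiths transversality, the terms with $k<r$ lie in $F^1$. Hence the image of $\xi$ in $H/F^1=H^{r+1}(\cD,\cO)$ has the form $t^{r+1}e$, where $e|_D$ is a non-zero multiple of $\theta^r(y_0)$. Here $y_0\in H^1(D,\Omega^r_D)$ is the class of $y$, which can be chosen freely, and $\theta$ is the product with the Kodaira--Spencer class.

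Pulling the lift back by $\varphi$ gives a class in $H^{r+1}(\hat Y,\cL^{\leq r})$. Its image in $H^{r+1}(Y,I)$ comes from a class in $H^{r+1}(Y,I^{r+1})$ whose reduction is
\[
x_0^{r+1}\,e|_D\in H^{r+1}(D,\cO_D(r+1))\,.
\]
Since $0<r<\dim D$, we have $H^r(D,\cO_D(k))=0$ for all $k$, so $H^{r+1}(Y,I^{r+1})$ injects into $H^{r+1}(Y,I)$. It thus suffices to find $y_0$ with $x_0^{r+1}\theta^r(y_0)\neq0$. This may be done over $\mathbf C$.

Let $J=\mathbf C[x_0,\dots,x_d]/(x_0^{N-1},\dots,x_d^{N-1})$ be the Jacobian ring. By Griffiths and Carlson--Griffiths \cite{CG}, the primitive part of $H^q(D,\Omega_D^{d-1-q})$ is $J_{(q+1)N-d-1}$. Up to non-zero constants, $\theta$ is multiplication by $h$, and Serre duality is multiplication into the socle, which is spanned by $(x_0\cdots x_d)^{N-2}$. The monomial $x_0^{r+1}h^r$ divides this generator, because $r+1+rd\leq N-2$. Factor the quotient as $y_0a$, with monomials $y_0$ of degree $2N-d-1$ and $a$ of degree $N-2d$. Then $a$ is a section of $\omega_D(-r-1)$, and it pairs non-trivially with $x_0^{r+1}\theta^r(y_0)$.
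\end{proof}

\begin{paragr}\label{cyclic}
Let $\Phi$ be the fibre of $K^B\to\KH$. We need the following results about $\QQ$-algebras $A$ essentially of finite type.
\begin{itemize}
\item[(a)] There is a natural equivalence $\Phi\simeq\cofib(\HC\to L_\cdh\HC)$, where $\HC$ is cyclic homology over $\QQ$. The Hodge decomposition gives a natural direct summand
\[
\Phi^{(r)}(A)=\cofib\big(\HC^{(r)}(A)\To\mathbf R\Gamma_\cdh(A,\Omega^{\leq r})[2r]\big)\,,
\]
and $\HC^{(r)}(A)$ has no homotopy in degrees $<r$. On regular schemes, the cdh and Zariski cohomology of $\Omega^p$ agree. See \cite{CHSW} and \cite[\S\S1--2]{CHW1}.
\item[(b)] The image of $\pi_m\Phi^{(r)}(A)$ in $K_m(A)\otimes\QQ$ lies in the sum of the Adams eigenspaces of weight $\geq r+1$. See \cite{CHW2} and, for the form used here, \cite[Theorem 1.1 and \S1.2]{EM}.
\item[(c)] If $A$ is local and $m\geq0$, then $K_m(A)\otimes\QQ$ has weights $\leq m$. This is Soul\'e's bound in terms of the stable rank \cite[Th\'eor\`eme 1]{Sou}.
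\end{itemize}
\end{paragr}

\begin{prop}\label{exQ}
The ring $R$ of \ref{hyp} satisfies $o_{r,0}(R)\neq0$.
\end{prop}

\begin{proof}
Put $V=H^{r+1}(Y,I)$. This is the top cohomology of $I$, since the fibres of $Y\to\Spec R$ have dimension $\leq r+1$. For a polynomial $\QQ$-algebra $P$, the blow-up square gives
\[
\mathbf R\Gamma_\cdh(R\otimes P,\Omega^{\leq r})\simeq\Omega_P^{\leq r}\oplus\mathbf R\Gamma\big(Y,(\cL\otimes\Omega_P)^{\leq r}\big)\,.
\]
The projections $\cL\to I$ and $\mathbf R\Gamma(Y,I)\to V[-r-1]$ thus give a map, natural in $P$,
\[
\mathbf R\Gamma_\cdh(R\otimes P,\Omega^{\leq r})[2r]\To V\otimes\Omega_P^{\leq r}[r-1]\,.
\]
Its target has no homotopy in degrees $\geq r$, so by \ref{cyclic}(a) it factors canonically through $\Phi^{(r)}(R\otimes P)$. By the Poincar\'e lemma, the connective cover of the target is the constant functor $V[r-1]$. We get a natural map $\tau_{\geq0}\Phi(R\otimes P)\to V[r-1]$, and hence a map
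\[
|\tau_{\geq0}\Phi|(R)\To V[r-1]\,.
\]
By Lemma \ref{hodge}, some $z\in\pi_{r-1}\Phi^{(r)}(R)$ has non-zero image in $V$. So $z$ has infinite order in $\pi_{r-1}|\tau_{\geq0}\Phi|(R)$. By \ref{cyclic}(b) and (c), its image in $K_{r-1}(R)$ is torsion. After replacing $z$ by a non-zero multiple, we may write $z=\partial w$ with $w\in\KH_r(R)$.

Let $\Phi'$ be the fibre of $K_{\geq0}\to\tau_{\geq0}\KH$. Its connective cover is $\tau_{\geq0}\Phi$. Its only other homotopy group is $\pi_{-1}$, which is a quotient of $\KH_0$ and is therefore homotopy invariant. Hence $\pi_{r-1}|\Phi'|=\pi_{r-1}|\tau_{\geq0}\Phi|$. In the fibre sequence
\[
|\Phi'|(R)\To|K_{\geq0}|(R)\To\tau_{\geq0}\KH(R)\,,
\]
the class $w$ therefore has non-zero boundary. It does not lift to $\pi_r|K_{\geq0}|(R)$, which proves the proposition.
\end{proof}

\begin{thm}\label{sharp}
Let $i,j\geq0$. There is an affine scheme $S$ of finite type over $\QQ$, of dimension $i+j+2$, such that $c_{i,j}$ is not surjective for $X=S$. If $i\leq1$, then for every prime $p$ there is an affine scheme of finite type over $\FF_p$ for which $c_{i,j}$ is not surjective.

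Consequently, $c_{i,j}$ is bijective for all $S$ and $X$ as in Theorem \ref{main} if and only if $i\geq2$ and $i+j\geq d-1$. It is bijective for all such $\QQ$-schemes if and only if $i+j\geq d-1$.
\end{thm}

\begin{proof}
Suppose $j=0$. Over $\FF_p$, use Propositions \ref{ex0} and \ref{exp}. Over $\QQ$, use Proposition \ref{ex0} if $i=0$. If $i\geq1$, use Proposition \ref{exQ} with $r=i$, and extend the class $w$ to a principal open neighbourhood of the origin. Both examples over $\QQ$ are hypersurfaces of dimension $i+2$ in smooth affine schemes. The general case follows by applying Lemma \ref{double} $j$ times.
\end{proof}

\begin{rem}
The bound $n\geq3$ of Corollary \ref{KV} is also optimal in positive characteristic. If $R$ is as in Proposition \ref{exp}, Lemma \ref{Gm} with $a=j=1$ shows that $\KV_2(R[z^{\pm1}])\to\KH_2(R[z^{\pm1}])$ is not surjective.
\end{rem}

\section{Descent by blow-ups before stabilization}

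\begin{paragr}
For a scheme $X$, let $\cK(X)$ be the space of maps from $X$ to $\ZZ\times\BGL_\infty$ in the unstable homotopy theory over $X$. By Proposition \ref{affine}, $\cK$ is the Zariski sheaf on all schemes which extends $\Omega^\infty|K_{\geq0}|$ from affine schemes. Recall that an abstract blow-up with centre $Z$ is a proper morphism $X'\to X$ which is an isomorphism over the complement of the closed subscheme $Z\subset X$.
\end{paragr}

\begin{thm}\label{descent}
Let $X'\to X$ be an abstract blow-up of finite dimensional noetherian schemes, with centre $Z$, and put $Z'=Z\times_XX'$. Assume that $X_\QQ$ and $X'_\QQ$ have dimension $\leq d$, and let $n=\max(2,d-1)$. Then the square
\[
\begin{array}{ccc}
\Omega^n\cK(X)&\To&\Omega^n\cK(X')\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Omega^n\cK(Z)&\To&\Omega^n\cK(Z')
\end{array}
\]
is homotopy cartesian. In particular, $\Omega^2\cK$ satisfies cdh descent on finite dimensional noetherian schemes of positive characteristic.
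\end{thm}

\begin{proof}
Theorem \ref{main} with $j=0$, applied over each of the four schemes, identifies this square with the one for $\Omega^{\infty+n}\KH$. The latter is homotopy cartesian by \cite[Th\'eor\`eme 3.9]{Cis}.
\end{proof}

The classical Mayer--Vietoris sequence of Karoubi and Villamayor requires a $\mathit{GL}$-fibration \cite[IV.11]{Kbook}. In positive characteristic, this hypothesis only matters in low degrees.

\begin{cor}
Let $A\to B$ be a map of associative rings of positive characteristic, carrying an ideal $I$ isomorphically onto an ideal of $B$. There is a long exact sequence
\[
\cdots\to\KV_{n+1}(B/I)\to\KV_n(A)\to\KV_n(B)\oplus\KV_n(A/I)\to\KV_n(B/I)\to\cdots
\]
ending with $\KV_3(B/I)$.
\end{cor}

\begin{proof}
Combine Corollary \ref{KV} with excision for $\KH$ \cite{W89}.
\end{proof}

\end{document}
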